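\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\tw}{\mathrm{tw}}
\newcommand{\mv}{\mathrm{mv}}
\newcommand{\bp}{\bar\psi}
\newcommand{\cor}[1]{\big\langle\!\big\langle #1\big\rangle\!\big\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\age}{age}
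\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\spc}{sp}

\begin{document}
\title{A mirror theorem in all genera without convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a mirror theorem in every genus for every smooth complete intersection in a proper toric Deligne--Mumford stack. The genus zero $I$-function is completed to a square matrix of hypergeometric series, and the Feynman sum defined by this matrix turns all Gromov--Witten classes into algebraic functions of the Novikov variables. There is no convexity, positivity, Calabi--Yau or semisimplicity assumption. Primitive, odd and twisted insertions are allowed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A genus zero mirror theorem places an explicit hypergeometric series on Givental's Lagrangian cone. Wang \cite{Wang} proved one for all smooth complete intersections in proper toric Deligne--Mumford stacks, with no convexity condition on the defining bundle. Zhou's wall-crossing theorem \cite{Zhou} and Webb's formulas \cite{Webb} extend it to nonabelian quotients. Janda, Sultani and Zhou \cite{JSZ} use extended presentations to reach twisted insertions.

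In higher genus one expects that a sum over stable graphs, with propagators built from the genus zero series, removes the transcendental part of Gromov--Witten theory. For toric targets this follows from Givental's formula \cite{Giv1,Zong}, which uses isolated torus fixed points. For Calabi--Yau threefolds it is the Feynman rule of Bershadsky, Cecotti, Ooguri and Vafa \cite{BCOV}. The rule was proved for the quintic by Chang, Guo and Li \cite{CGL}; see also \cite{GJR}, and \cite{Lei} for other one-parameter threefolds. Zhou's theorem holds in all genera, but for $g>0$ it compares two unknown sets of invariants.

We prove a theorem of this kind for all the targets of \cite{Wang}. Two things are missing in that generality. The derivatives of the $I$-function need not span the cohomology, so they do not determine the propagators. Also, when neither the defining bundle nor the canonical bundle has a sign, there is no evident source of degree bounds.

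\subsection{Main results and ideas of proof}

\subsubsection{The $I$-matrix}
A \emph{presentation} consists of a torus $G$, representations $W=\bigoplus_{i=1}^n\C_{\rho_i}$ and $E=\bigoplus_{b=1}^c\C_{\tau_b}$, a character $\theta$, and an equivariant map $s:W\to E$. We require that $\C[W]^G=\C$, that $W^{ss}(\theta)=W^s(\theta)$, and that $s$ is transverse to zero on $W^{ss}$. Put
\[
AY=s^{-1}(0),\qquad Y=[AY^{ss}/G]\subset X=[W^{ss}/G],
\]
and assume $Y\ne\emptyset$. Let $H$ be the Chen--Ruan cohomology of $Y$ over $\C$, with pairing $\eta=(\ ,\ )$. Deforming $s$ changes neither the Gromov--Witten theory nor the $I$-function, so we take $s$ general.

Fix a sufficiently divisible integer $\ell$. Let $\Lambda$ be the ring of power series in $q^\beta$, where $\beta\in\frac1\ell\Hom(\chi(G),\Z)$ is nonnegative on the GIT chamber of $\theta$. Let $\fm$ be its maximal ideal and $\C(q)$ the field generated by the $q^\beta$. Tensor products with Novikov rings are completed. Write $D_\chi=c_1(L_\chi)$ for a character $\chi$, and
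\[
C_d(D)=\frac{\prod_{d<j<0}(D+jz)}{\prod_{0<j\le d}(D+jz)}\qquad(j\in d+\Z).
\]
The $I$-function of \cite{Wang}, without its exponential factor, is
\[
I(q,z)=\sum_\beta q^\beta I_\beta(z),\qquad
I_\beta=\frac{\prod_iC_{\beta(\rho_i)}(D_{\rho_i})}{\prod_bC_{\beta(\tau_b)}(D_{\tau_b})}\,[Y_\beta]^{\vir}.
\]
Here $[Y_\beta]^{\vir}$ is the localized Euler class of the $s_b$ with $\beta(\tau_b)\in\Z_{\ge0}$, on the stratum of $X$ where $x_i=0$ unless $\beta(\rho_i)\in\Z_{\geq0}$. It is placed in the sector of $e^{-2\pi\sqrt{-1}\beta}$.

Let $\phi_1,\dots,\phi_r$ be a homogeneous basis of $H$, each element lying in one sector. In \S\ref{subsec:frame} we construct hypergeometric series
\[
I_a(q,z)=\phi_a+O(q),\qquad 1\le a\le r,
\]
of the same shape as $I$; see \eqref{eq:explicit}. We call $(I_1,\dots,I_r)$ an \emph{$I$-matrix}.

For even $\sigma\in H\otimes\fm$, the Gromov--Witten classes at $\sigma$ are
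\[
\Omega^\sigma_{g,m}(a_1,\dots,a_m)=\sum_{\beta,l}\frac{q^\beta}{l!}\,
\mathrm{st}_*\Big(\prod_{i\le m}ev_i^*a_i\prod_{i>m}ev_i^*\sigma\cap[\mathcal K_{g,m+l}(Y,\beta)]^{\vir}\Big),
\]
where $\mathrm{st}$ is the map to $\Mb_{g,m}$. For $v\in H[[z]]\otimes\Lambda$ with $v\equiv1$ modulo $\fm$, put
\[
\Omega^{\sigma,v}_{g,m}(a_1,\dots,a_m)=\sum_{l\geq 0}\frac1{l!}\,p_{l*}\,
\Omega^\sigma_{g,m+l}\big(a_1,\dots,a_m,(\psi-\psi v(-\psi))^{\otimes l}\big),
\]
where $p_l$ forgets the last $l$ markings. If $v=I_0\cdot1$ for a scalar series $I_0$, this equals $I_0^{2-2g-m}\Omega^\sigma_{g,m}$.

Let $(H',\eta')$ be another space with a nondegenerate pairing. An invertible $B\in\Hom(H',H)[[z]]$ is \emph{unitary} if $(B(-z)a,B(z)b)=\eta'(a,b)$. In that case $\Omega\cdot B$ denotes the sum over stable graphs $\Gamma$, weighted by $1/|\mathrm{Aut}\,\Gamma|$, with $\Omega$ at the vertices, $B(-\psi)a_i$ at the legs, and
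\begin{equation}\label{eq:edge}
\frac{\eta^{-1}-\big(B(-\psi)\otimes B(-\psi')\big)\eta'^{-1}}{\psi+\psi'}
\end{equation}
at the edges. The operators $S_\sigma^*(z)$ and $\nabla_\chi$ below are the fundamental solution and the quantum connection, recalled in \S\ref{subsec:gw}.

\begin{theorem}[Main Theorem]\label{thm:main}
For every presentation and every $I$-matrix there are an element $\sigma\in H\otimes\fm$ and a finite extension $K\subset\Frac\Lambda$ of $\C(q)$ with the following properties.
\begin{enumerate}
\item We have $I=S_\sigma^*v$ and $I_a=S_\sigma^*e_a$, where $v,e_a\in H[z]\otimes\Lambda$, and $v\equiv1$, $e_a\equiv\phi_a$ modulo $\fm$.
\item The entries of the matrix $\Phi_{ab}(z)=(I_a(-z),I_b(z))$ lie in $K[[z]]$. So do the coordinates of $v$ and of all $\nabla_\chi e_a$ in the basis $e=(e_1,\dots,e_r)$.
\item Let $\hat e=e\cdot\big(\Phi(0)^{-1}\Phi(z)\big)^{-1/2}$, which is unitary for $\eta'=\Phi(0)$, and let
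\[
\Omega^B=\Omega^{\sigma,v}\cdot\hat e .
\]
For all $g\ge0$ and $m\ge1$ with $2g-2+m>0$, every component of the tensor $\Omega^B_{g,m}$ lies in $H^*(\Mb_{g,m})\otimes K$.
\end{enumerate}
\end{theorem}

The first identity in (1) is the theorem of \cite{Wang} for $I$. The second is a Birkhoff factorization, so $\sigma$, $v$ and $\hat e$ are computed from the hypergeometric series alone. Both operations leading from $\Omega^\sigma$ to $\Omega^B$ are invertible. Thus the whole Gromov--Witten theory of $Y$, with degrees recorded by characters of $G$, is given by a Feynman sum with propagators determined by the $I$-matrix and with algebraic vertices. One field $K$ serves for all genera. In general it is larger than $\C(q)$; see \S\ref{sec:example}.

Put $\kappa_Y=\sum\rho_i-\sum\tau_b$. If $\beta(\kappa_Y)$ has the same strict sign for all $\beta\neq0$, then (2) and (3) hold for dimension reasons. They have content when $\beta(\kappa_Y)$ can vanish or change sign. This happens for Calabi--Yau orbifolds and Calabi--Yau fibrations. It also happens for Fano targets, once the presentation is extended so that $\sigma$ moves in directions of higher degree.

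\begin{corollary}[Finite generation]\label{cor:fg}
Suppose that $\beta(\kappa_Y)\ge0$ for all $q^\beta\in\Lambda$, and that $Y$ is connected with trivial generic stabilizer. Then $e$ is polynomial in $z$ and $v=I_0\cdot1$. The $K$-algebra generated by $I_0^{-1}$, $(\det e(0))^{-1}$ and the finitely many coefficients of $e$ is closed under the logarithmic derivatives in $q$. It contains the coefficients of $\Omega^\sigma_{g,m}$ for all $g,m$.
\end{corollary}

\subsubsection{Sketch of the proof of the main theorem}
We realize $Y$ as a $\C^*$-fixed locus in a smooth noncompact stack $M$ on which all curves have positive anticanonical degree. The equivariant Gromov--Witten classes of $M$ are then polynomials in its Novikov variables. Localization expresses them as a graph sum over the fixed loci. The summand belonging to $Y$ is split off by a spectral projector, which is algebraic.

The theory of $Y$ is a limit of this summand. To take the limit we need an algebraic basis that remains a basis there. We obtain it from quasimaps whose value at $0\in\PP^1$ is lifted to a resolution of the affine cone. Every class of $H$ can be inserted in this way, and the limit of the basis is the $I$-matrix.

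\begin{remark}
Several ideas are borrowed. Playing a localization graph sum against the polynomiality of a master theory is the strategy of \cite{CGL}. Fan and Lee \cite{FL} use a smooth master space with a hypersurface as a fixed locus. Our $M$ is a Grassmannian variant of the Fano hosts of \cite{KKLL}. Proposition \ref{prop:loc} follows the method of \cite{Giv1,CGT}. Lemma \ref{lem:cap} adapts the graph space argument of \cite{CK}, or the capped vertex of \cite{Ok}, to insertions on a resolution. The extension by twisted sectors is that of \cite{JSZ}.
\end{remark}

\begin{remark}
We do not determine $K$, and we do not bound the degrees or locate the poles of the algebraic functions. For the quintic, the theorem of \cite{CGL} is sharper in these respects.
\end{remark}

\subsection{Outline}
Section \ref{sec:back} recalls the tools and introduces insertions on a resolution. Section \ref{sec:geom} constructs the $I$-matrix and prepares the presentation. The master space is built in \S\ref{sec:master} and localized in \S\ref{sec:loc}. The main theorem is proved in \S\ref{sec:proof}, and \S\ref{sec:example} contains two examples.

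\medskip
\noindent\textbf{Notation.} Degrees of classes are complex Chen--Ruan degrees. Odd classes obey the Koszul sign rule, and all bases are homogeneous for parity. We write $\psi$ for cotangent classes on $\Mb_{g,m}$, and $\bp$ for those of the coarse curves on spaces of maps. The derivation $\partial_\chi$ is given by $\partial_\chi q^\beta=\beta(\chi)q^\beta$, and $[\ ]_+$ keeps the nonnegative powers of $z$.

\section{Background on Gromov--Witten classes and quasimaps}\label{sec:back}

\subsection{Gromov--Witten classes}\label{subsec:gw}
We use the conventions of \cite{AGV,Tseng}. Double brackets $\cor{\cdots}_\sigma$ denote genus zero correlators, summed over all degrees and any number of further insertions of $\sigma$. Put
\[
S_\sigma(z)a=a+\sum_\alpha\cor{\tfrac{a}{z-\bp},\phi_\alpha}_\sigma\phi^\alpha ,
\]
and let $S_\sigma^*(z)$ be its adjoint. Then $S^*_\sigma(z)S_\sigma(-z)=1$, the $J$-function is $S^*_\sigma(z)1$, and
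\begin{gather}
\sum_{\alpha,\alpha'}\cor{\tfrac{\phi_\alpha}{z-\bp},\tfrac{\phi_{\alpha'}}{z'-\bp}}_\sigma\,\phi^\alpha\otimes\phi^{\alpha'}
=\frac{(S_\sigma^*(z)\otimes S_\sigma^*(z'))\eta^{-1}-\eta^{-1}}{z+z'},\label{eq:two}\\
(z\partial_\chi+D_\chi)S^*_\sigma=S^*_\sigma\nabla_\chi,\qquad
\nabla_\chi=z\partial_\chi+(D_\chi+\partial_\chi\sigma)\star_\sigma .\label{eq:conn}
\end{gather}
These identities hold in equivariant and twisted theories as well.

The next two facts hold for a proper target, possibly twisted by an invertible multiplicative class \cite{Giv2}, \cite[Appendix 2]{CG}, \cite{Tseng}. Let $\epsilon\in H[[z]]\otimes\fm$ be even, and let $\cor{\cdots}_\epsilon$ have further insertions $\epsilon(\bp)$. Put
\[
J(\epsilon,z)=1+\frac{\epsilon(-z)}z+\sum_\alpha\cor{\tfrac{\phi_\alpha}{z(z-\bp)}}_\epsilon\phi^\alpha .
\]

\smallskip
\noindent\textbf{(A)} There is a unique $\sigma\in H\otimes\fm$ such that $v=S_\sigma(-z)J(\epsilon,z)$ has no negative powers of $z$. The two-point correlators at $\epsilon$ equal those at $\sigma$. For $a\in H[[z]]$,
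\begin{equation}\label{eq:tangent}
a(z)+\sum_\alpha\cor{a(\bp),\tfrac{\phi_\alpha}{-z-\bp}}_\epsilon\phi^\alpha=S^*_\sigma(-z)[S_\sigma(z)a(z)]_+ .
\end{equation}
Since $S_\sigma(-z)1=1-\sigma/z+O(z^{-2})$, the point $\sigma$ is found by iterating
\begin{equation}\label{eq:iterate}
\sigma=\big[S_\sigma(-z)(J(\epsilon,z)-1)\big]_{z^{-1}} .
\end{equation}

\smallskip
\noindent\textbf{(B)} Take the virtual classes with insertions $a_1(\bp),\dots,a_m(\bp)$ and any number of insertions $\epsilon(\bp)$. The sum of their push-forwards to $\Mb_{g,m}$ is
\[
\Omega^{\sigma,v}_{g,m}\big([S_\sigma a_1]_+(\psi),\dots,[S_\sigma a_m]_+(\psi)\big).
\]
This is the ancestor--descendant relation, whose proof allows an arbitrary class pulled back from the moduli of curves, together with the identity $[S_\sigma(\epsilon-\sigma)]_+=z-zv(-z)$.

\smallskip
Graph sums compose:
\begin{equation}\label{eq:compose}
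(\Omega\cdot B)\cdot B'=\Omega\cdot(BB').
\end{equation}
Indeed, the left side is a sum over graphs with two kinds of edges, whose bivectors add up to \eqref{eq:edge} for $BB'$; see \cite[\S2]{PPZ}.

Any basis $e(z)$ can be made unitary as in Theorem \ref{thm:main}. Let $\Phi(z)$ be its Gram matrix and $U=\Phi(0)^{-1}\Phi(z)$. Then $U(-z)^{t}\Phi(0)=\Phi(0)U(z)$, so $\hat e=eU^{-1/2}$ has Gram matrix $\Phi(0)$.

\subsection{Quasimap wall-crossing}
Let $A$ be an affine variety with local complete intersection singularities, acted on by a reductive group $\widehat G$. Let $\kappa$ be a character such that $A^{ss}=A^s$ is smooth and nonempty, and put $M=[A^{ss}/\widehat G]$. The $I$-function $I^M$ is defined by $\C^*$-localization on spaces of quasimaps from a parametrized $\PP^1$ with an orbifold point at $\infty$. One takes the fixed components on which all the degree is at $0$, and pushes forward by evaluation at $\infty$ \cite{CCK}.

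\begin{theorem}[Zhou {\cite[\S1]{Zhou}}]\label{thm:zhou}
Let $\epsilon(-z)=[zI^M-z]_+$. Then $I^M=J(\epsilon,z)$, and the two-point genus zero $0+$-stable quasimap correlators equal the Gromov--Witten correlators $\cor{\ ,\ }_\epsilon$.
\end{theorem}

The stack $M$ need not be proper. We use the theorem equivariantly, for an action of $T=\C^*$ with positive weights on the affine quotient. This version follows by applying the theorem, in fiber degrees, to the mixed spaces $(M\times(\C^{j+1}\setminus0))/T$. They are GIT quotients of $A\times\C^{j+1}$ by $\widehat G\times T$, where $\C^{j+1}$ has weight $-1$ and the character is $(\kappa,-j')$ with $j'\gg0$.

For a presentation of $Y$ the same definition gives the series $I$ \cite{Wang,Webb}. One uses the tangent complex $[\mathfrak g\to W\to E]$ there, whether or not $s$ is a regular sequence \cite{JSZ}.

\subsection{Insertions on a resolution}
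Let $Z$ be a smooth $\widehat G$-variety with a projective equivariant map to $A$, and let $\gamma\in H^*_{\widehat G}(Z)$. Consider quasimaps $f$ from the parametrized curve, together with a lift of $f(0)$ to $[Z/\widehat G]$.

This space has an obstruction theory $R\pi_*(f^*\mathbb T_{[A/\widehat G]}(-0))$ relative to the smooth stack $[Z/\widehat G]$. It is perfect, by the argument of \cite[\S4.5]{CKM}. Namely, $f^*\mathbb T$ has no cohomology in degree $-1$, and its cohomology in degree $1$ is supported at the finitely many base points. Hence the hypercohomology of any twist of it lies in degrees $0$ and $1$.

Define $I_{Z,\gamma}$ in the same way as the $I$-function, using this space and inserting $\gamma$ at the lift.

\begin{lemma}\label{lem:cap}
Suppose that $\sigma=[zI^M-z]_+$ is independent of $z$. Then $I_{Z,\gamma}=S^*_\sigma(z)P(z)$, where every Novikov coefficient of $P$ is a polynomial in $z$ whose coefficients are nonlocalized classes on the inertia stack of $M$. The same holds $T$-equivariantly.
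\end{lemma}

\begin{proof}
In the one-pointed $0+$-stable graph space of \cite{CCK}, take the substack where the marking lies over $\infty\in\PP^1$. Rational tails are excluded, so the domain is the parametrized component with a possibly empty chain attached at $\infty$. In particular $0$ is an ordinary smooth point, and we may add a lift of $f(0)$ to $[Z/\widehat G]$. The resulting stack is proper over the affine quotient and has a virtual class as above. Cap this class with $\gamma$, push it forward by evaluation at the marking, and sum over degrees. Evaluation is proper and $\C^*$-invariant, so the result $P(z)$ has the stated form.

On a $\C^*$-fixed component, the parametrized curve carries one of the quasimaps defining $I_{Z,\gamma}$. The chain, if present, is an arbitrary two-pointed $0+$-stable quasimap, and the node contributes $(-z-\bp)^{-1}$. Virtual localization \cite{GP} gives
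\[
P(z)=I_{Z,\gamma}(z)+\sum_{d\neq0}\sum_\alpha q^d\Big\langle\frac{I_{Z,\gamma}(z)}{-z-\bp},\phi_\alpha\Big\rangle^{0+}_{0,2,d}\phi^\alpha .
\]
By Theorem \ref{thm:zhou}, the right side is $S_\sigma(-z)I_{Z,\gamma}(z)$.
\end{proof}

\section{Geometry of extended presentations}\label{sec:geom}

\subsection{Extensions}
Fix a presentation. Take finitely many triples
\[
(\beta_j,v_j,o_j)\in\Hom(\chi(G),\Q)\times\Q_{\ge0}^n\times\Q^c
\]
such that $v_{ji}+\beta_j(\rho_i)$ and $o_{jb}+\beta_j(\tau_b)$ are integers, and $\langle v_j,\alpha\rangle\ge o_{jb}$ for every monomial $x^\alpha$ of weight $\tau_b$. For each $j$, add a factor $\C^*$ to $G$, with standard character $\delta_j$, and add a coordinate $w_j$ of weight $\delta_j$. Write $\tilde\chi=\chi-\sum_j\beta_j(\chi)\delta_j$ for $\chi\in\chi(G)$. Give $x_i$ the weight $\tilde\rho_i-\sum_jv_{ji}\delta_j$, and replace each monomial of $s_b$ as follows:
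\[
x^\alpha\longmapsto x^\alpha\prod_jw_j^{\langle v_j,\alpha\rangle-o_{jb}} .
\]
The new equation has weight $\tilde\tau_b-\sum_jo_{jb}\delta_j$, and it is general if $s_b$ is. For the new stability take a multiple of $\tilde\theta+\sum_jr_j\delta_j$, with any rational $r_j>0$.

A monomial whose weight is a positive multiple of this character contains every $w_j$, and its $x$-part has $G$-weight a positive multiple of $\theta$. Hence the new semistable locus is $\{x\in W^{ss},\ \text{all }w_j\ne0\}$. There are no nonconstant invariants. We have therefore obtained a new presentation of $Y\subset X$, which we call an \emph{extension}.

For a degree $d$ of the extension we write
\[
q^d=q^\beta\prod_jt_j^{d(\delta_j)},\qquad\text{where }\beta(\chi)=d(\tilde\chi).
\]
If $d$ is the degree of a quasimap, then $d(\delta_j)\geq0$, and $\beta$ is nonnegative on the chamber of $\theta$. The reason is that powers of the corresponding line bundles have monomial sections that do not vanish at a given stable point. Quasimaps with all $d(\delta_j)=0$ are the quasimaps of the original presentation.

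\subsection{Construction of the $I$-matrix}\label{subsec:frame}
We first compute $I_{Z,\gamma}$ for a presentation and a projective map $\pi:Z\to AY$. Let $Z^\beta$ be the fixed locus of the rational cocharacter $\beta$. Let $W^+_\beta$ be the sum of the $\C_{\rho_i}$ with $\beta(\rho_i)\in\Z_{>0}$, and put
\[
F^Z_\beta=\big[\{(y,x)\in Z^\beta\times W_\beta^+:\ \pi(y)+x\in AY^{ss}\}/G\big].
\]
Give it the localized Euler class of the equations $s_b(\pi(y)+x)$ with $\beta(\tau_b)\in\Z_{>0}$. Put $ev(y,x)=\pi(y)+x$. Then
\begin{equation}\label{eq:explicit}
I_{Z,\gamma}=\sum_\beta q^\beta\,
\frac{\prod_iC_{\beta(\rho_i)-1}(D_{\rho_i})}{\prod_bC_{\beta(\tau_b)-1}(D_{\tau_b})}\;
ev_*\bigg(\Big(\frac{\gamma}{e_G(N_{Z^\beta/Z})}\Big)^{(\beta)}\cap[F_\beta^Z]^{\vir}\bigg).
\end{equation}
The superscript $(\beta)$ is the shift $D_\chi\mapsto D_\chi+\beta(\chi)z$ on $H_G^*(Z^\beta)$, that is, the pull-back along $(g,t)\mapsto g\beta(t)$. The term of degree $\beta$ lies in the same sector as $I_\beta$.

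To check \eqref{eq:explicit}, note that a fixed quasimap has monomial coordinates of degrees $\beta(\rho_i)\in\Z_{\ge0}$, and that $\C^*$ acts on the fiber at $0$ through $\beta$. So the fixed locus is $F_\beta^Z$, and the moving part of $TZ$ is $N_{Z^\beta/Z}$. For a line bundle $L$ of degree $d$, the moving part of $R\Gamma(L(-0))$ has inverse Euler class $C_{d-1}(c_1(L))$. Its fixed part is a line if $d\in\Z_{>0}$, and is zero otherwise. Applying this to $[\mathfrak g\to W\to E]$ gives the formula. Only finitely many spaces $F^Z_\beta$ occur, so the series is hypergeometric.

We use two consequences of Deligne's theory of weights \cite{Del}, applied to approximations of the Borel construction.
\begin{enumerate}
\item[(P1)] If $U$ is an invariant open subset of a smooth variety and its equivariant cohomology is pure, then every equivariant class on $U$ extends.
\item[(P2)] If $Z$ is smooth and projective over $W$, then $H^*_G(Z)$ is pure. Indeed, a cocharacter of $G$ contracts $W$ to $0$, so $Z$ has the cohomology of its projective fiber over $0$.
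\end{enumerate}

For each of the finitely many $h\in G$ with $(AY^{ss})^h\ne\emptyset$, choose $\beta_h$ with $e^{2\pi\sqrt{-1}\beta_h}=h$. Put
\[
v_{hi}=\lceil\beta_h(\rho_i)\rceil-\beta_h(\rho_i),\qquad
o_{hb}=\lceil\beta_h(\tau_b)\rceil-\beta_h(\tau_b).
\]
For a monomial $x^\alpha$ of $s_b$, the number $\langle v_h,\alpha\rangle$ is nonnegative and congruent to $o_{hb}\in[0,1)$ modulo $\Z$. So these triples define an extension, the \emph{extension by sectors}. Denote its group by $G'$ and its affine cone by $AY'$.

Let $x^h$ be the projection of $x$ to $W^h$. Let $U_h\subset AY'$ be the locus where $w_h=0$, the other new coordinates are nonzero, and $x^h\in W^{ss}$. Normalize those other coordinates to $1$. The equations with $o_{hb}=0$ then read $s_b(x^h)=0$. An equation with $o_{hb}>0$ reads
\[
\sum_{i:\,v_{hi}=o_{hb}}\frac{\partial s_b}{\partial x_i}(x^h)\,x_i+\big(\text{a polynomial in the }x_i\text{ with }v_{hi}<o_{hb}\big)=0 .
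\]
The differential $ds$ at $x^h$ is surjective on each eigenspace of $h$. Hence this slice of $U_h$ is an iterated affine bundle over $(AY^{ss})^h$. In particular $U_h$ is smooth. The ring $H^*_{G'}(U_h)$ is a polynomial ring in one variable over $H^*([(AY^{ss})^h/G])$, so it is pure.

Let $Z_h$ be an equivariant projective resolution of the closure of $U_h$ that is an isomorphism over $U_h$. Suppose $\phi_a$ lies in the sector of $h^{-1}$. By (P1), its pull-back to $U_h$ extends to a homogeneous class $\gamma_a\in H^*_{G'}(Z_h)$.

The series $I_{Z_h,\gamma_a}$ is divisible by $t_h$, since $w_h$ vanishes at $0$. Let $d_h$ be the degree with $q^{d_h}=t_h$. In this degree $x_i$ has degree $-v_{hi}$, and the fixed locus in \eqref{eq:explicit} is $[(AY^{ss})^h/G]$ with its fundamental class. The factors $C$ cancel the normal bundle of $\{x=x^h\}$ in $U_h$. So the coefficient of $q^{d_h}$ is $\phi_a$.

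\begin{definition}
The series $I_a=\sum_\beta q^\beta I_{a,\beta}$ is the value of $t_h^{-1}I_{Z_h,\gamma_a}$ at $t=0$. It satisfies $I_a\equiv\phi_a$ modulo $\fm$.
\end{definition}

\subsection{Good presentations}
The cone $AY$ is usually singular on the unstable locus. The following condition will keep these singularities out of the master space. Let $\zeta_b$ be the coordinates of $E^\vee$, and let $f=\sum_b\zeta_bs_b(x)$.

\begin{definition}
A presentation is \emph{good} if for every critical point $(x,\zeta)$ of $f$ with $\zeta\ne0$ there is a cocharacter $\xi$ of $G$ such that
\[
\xi(\rho_i)\ge0\ \text{ if }x_i\ne0,\qquad \xi(\tau_b)<0\ \text{ if }\zeta_b\ne0,\qquad\xi(\theta)<0 .
\]
\end{definition}

\begin{proposition}\label{prop:good}
Every presentation with general $s$ has a good extension.
\end{proposition}

\begin{proof}
We may assume $c\ge1$. Replace $\theta$ by a multiple, so that $\theta+\sum r_b\tau_b$ lies in its chamber whenever $r_b\ge0$ and $\sum r_b\le1$. Let $J$ index the coordinates $\mathbf x=(x,\zeta)$, and let $\mathcal A\subset\Z_{\ge0}^J$ be the set of exponents of $f$. The polytope
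\[
P=\Big\{\alpha\in\mathbb R_{\ge0}^J:\ \sum_i\alpha_i\rho_i=\theta+\sum_b\alpha_b\tau_b,\quad\sum_b\alpha_b=1\Big\}
\]
is simple. Its faces correspond to the sets of coordinates that vanish simultaneously somewhere on $W^{ss}\times(E^\vee\setminus0)$. Up to a constant, every affine function on $P$ is $\langle v,\cdot\rangle$ for a unique $v\ge0$ supported on such a set, and then $\min_P\langle v,\cdot\rangle=0$. Put $\ord(v)=\min_{\mathcal A}\langle v,\cdot\rangle$.

Choose integral vectors of this form on the rays of the normal fan of $P+\mathrm{Conv}(\mathcal A)$. Let $v_1,v_2,\dots$ be those with $\ord(v_j)>0$. We claim:
\begin{equation}\label{eq:linear}
\text{if }\alpha\in\mathcal A\text{ has total degree }\le1\text{ on the support of }v_j,\text{ then }\langle v_j,\alpha\rangle=\ord(v_j).
\end{equation}
Otherwise $\langle v_j,\alpha\rangle=v_{jk}>\ord(v_j)$ for some $k\in J$. No minimizing exponent then involves $\mathbf x_k$. A small change of $v_{jk}$ therefore changes neither the support of $v_j$ nor the set of minimizing exponents. As $v_j$ spans a ray, its support must be $\{k\}$. But then $\ord(v_j)=0$, a contradiction.

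Extend the presentation using $\beta_j=0$, the $x$-part of $v_j$, and $o_{jb}=\ord(v_j)-v_{jb}$. Take the stability $\theta'=\theta+\sum_j\ord(v_j)\delta_j$, and denote the new weights of the equations by $\tau'_b$. The new function is
\begin{equation}\label{eq:newf}
f'=\prod_jw_j^{-\ord(v_j)}\cdot f\circ\varpi,\qquad
\varpi(\mathbf x,w)=\Big(\mathbf x_k\prod_jw_j^{v_{jk}}\Big)_{k\in J}.
\end{equation}

Suppose that goodness fails at a critical point $\mathbf p=(x,\zeta,w)$ of $f'$. By Motzkin's transposition theorem, some monomial in $(x,w)$ that is nonzero at $\mathbf p$ has weight $n_0\theta'+\sum\alpha_b\tau'_b$. Here $n_0$ and the $\alpha_b$ are nonnegative integers, not all zero, and $\alpha_b=0$ if $\zeta_b=0$. Multiply it by $\prod\zeta_b^{\alpha_b}$ to get a monomial $\mathbf x^\alpha w^\mu$ that is nonzero at $\mathbf p$. Put $n_1=\sum\alpha_b$. Comparing weights gives
\[
\sum_i\alpha_i\rho_i=n_0\theta+\sum_b\alpha_b\tau_b,\qquad
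\mu_j=\langle v_j,\alpha\rangle-(n_1-n_0)\ord(v_j).
\]

\emph{Case $n_1<n_0$.} All $\mu_j$ are positive, so all $w_j$ are nonzero. Also $x\in W^{ss}$, by the choice of $\theta$. This contradicts the transversality of $s$.

\emph{Case $n_1=n_0$.} The monomial is the pull-back of $\mathbf x^\alpha$ by $\varpi$. So $\varpi(\mathbf p)$ lies in $W^{ss}\times(E^\vee\setminus0)$, where $df\neq0$. If all $w_j$ are nonzero, \eqref{eq:newf} contradicts $f'(\mathbf p)=0$ and $df'(\mathbf p)=0$.

Otherwise let $J_0$ be the set of coordinates vanishing at $\varpi(\mathbf p)$. It contains the support of each $v_j$ with $w_j=0$. Since $\ord(v_j)>0$, the function $f$ vanishes on $\{\mathbf x_k=0,\ k\in J_0\}$. Thus $\partial f/\partial\mathbf x_k$ is nonzero at $\varpi(\mathbf p)$ for some $k\in J_0$. Some monomial of $f$ is then $\mathbf x_k$ times variables outside $J_0$. By \eqref{eq:linear}, $v_{jk}=\ord(v_j)$ whenever $w_j=0$. Therefore
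\[
\frac{\partial f'}{\partial\mathbf x_k}=\prod_jw_j^{v_{jk}-\ord(v_j)}\cdot\frac{\partial f}{\partial\mathbf x_k}\circ\varpi
\]
is nonzero at $\mathbf p$, a contradiction.

\emph{Case $n_1>n_0$.} For every ray $v$ of the normal fan we have $\langle v,\alpha\rangle\ge(n_1-n_0)\ord(v)$. This is the inequality $\mu_j\ge0$ if $v=v_j$, and it is trivial for the other rays. These inequalities cut out $n_0P+(n_1-n_0)\mathrm{Conv}(\mathcal A)$, so $\alpha$ lies in this polytope. Choose $\alpha'\in\mathcal A$ that occurs with positive coefficient in a corresponding expression for $\alpha$. Then $\alpha_k=0$ implies $\alpha'_k=0$, and $\mu_j=0$ implies $\langle v_j,\alpha'\rangle=\ord(v_j)$.

So the monomial of $f'$ indexed by $\alpha'$ is nonzero on the orbit of $\mathbf p$ under the torus of all coordinates. There are finitely many such orbits and $s$ is general. By Bertini's theorem, $f'$ and $df'$ have no common zero on this orbit, again a contradiction.
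\end{proof}

\section{The master space}\label{sec:master}

\subsection{Construction of the master space}
Starting from the given presentation, take the extension by sectors and then a good extension. Finally add two coordinates whose weight is the stability character, and two equations setting them to zero. This last step changes neither the affine cone nor its tangent complex.

In this section $(W,G,\theta,E,s)$ and $\kappa_Y$ refer to the resulting data. We have $c\ge2$ and $\C[W]^G=\C$, and goodness still holds. Finitely many cocharacters $\xi$ suffice for it. Choose an open convex cone $\mathcal C\ni\theta$ on which these are all negative and on which the semistable locus of $AY$ is constant.

For $B\subset\{1,\dots,c\}$ put $\tau_B=\sum_{b\in B}\tau_b$, and put $\tau=\sum_b\tau_b$. Choose a positive multiple $\vartheta$ of $\theta$ such that
\begin{equation}\label{eq:vartheta}
\tau_B+(|B|-1)\vartheta\in\mathcal C\qquad\text{whenever }|B|\ge2 .
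\end{equation}
Let $k=\dim G$. Take characters $\omega_1,\dots,\omega_k\in\mathcal C$ and an even integer $N>c$. Introduce the variables
\[
y\in\C_{-\vartheta}^{N},\quad u\in\bigoplus_{j=1}^k\C_{-\omega_j},\quad p'\in\Hom(E,\C^c),\quad p''\in\Hom(\C_{-\vartheta}^N,\C^c),
\]
and define
\[
AM=\{(x,y,u,p',p''):\ p's(x)+p''y=0\},\qquad\widehat G=G\times GL_c .
\]
The part of $AM$ where $y\ne0$ is smooth and irreducible of codimension $c$, while $\{y=0\}$ has codimension $N>c$. So $AM$ is an integral complete intersection. The determinant of the tangent complex of $[AM/\widehat G]$ is the character
\[
\kappa=(N+c-1)\det+\kappa_Y-(c-1)(\tau-N\vartheta)-\sum_j\omega_j .
\]
The master space is $M=[AM^{ss}(\kappa)/\widehat G]$.

\begin{proposition}\label{prop:smooth}
For general $\omega_j$ and large $N$, the locus $AM^{ss}(\kappa)$ is smooth and equals the stable locus.
\end{proposition}

\begin{proof}
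Semi-invariants are spanned by products of maximal minors of $p=(p',p'')$ and monomials in $(x,y,u)$. Say that a minor has type $B$ if it uses the columns $B$ of $p'$. Its weight is $\det-\tau_B+(c-|B|)\vartheta$. Put
\begin{align*}
\chi_B&=N\big(\tau_B+(|B|-1)\vartheta\big)+\chi^0_B-\textstyle\sum_j\omega_j,\\
\chi_B^0&=\kappa_Y+(c-1)\big(\tau_B-\tau-(c-|B|)\vartheta\big).
\end{align*}
Comparing weights gives the following criterion.
\begin{itemize}
\item[($*$)] A point is semistable if and only if the convex hull of the $\chi_B$, over the types of its nonzero minors, meets the cone spanned by the weights of its nonzero coordinates $x,y,u$.
\end{itemize}
In particular $p$ has rank $c$ at a semistable point.

\emph{Smoothness.} Suppose that $p$ has rank $c$ and that a nonzero covector $\zeta'$ on $\C^c$ kills the differential of $p's+p''y$. Differentiating in $p$ gives $s(x)=0$ and $y=0$. Differentiating in $y$ gives $\zeta'p''=0$. So $\zeta=\zeta'p'$ is nonzero, and differentiating in $x$ shows that $(x,\zeta)$ is a critical point of $f$. Let $\xi$ be the cocharacter supplied by goodness.

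It is nonnegative on the weights of the nonzero $x_i$, and positive on the $-\omega_j$. Since $\zeta'p=(\zeta,0)$, the type $B$ of a nonzero minor contains some $b$ with $\zeta_b\ne0$. If $B=\{b\}$, then $\xi(\tau_B)<0$. If $|B|\ge2$, then $\xi$ is negative on the character \eqref{eq:vartheta}. For large $N$ we get $\xi(\chi_B)<0$ in both cases. By ($*$) the point is unstable.

\emph{Stability.} It suffices to show that semistable points have finite stabilizers. The group $GL_c$ acts freely on matrices of rank $c$. So suppose a nontrivial cocharacter of $G$ fixes $(x,y,u)$ and the kernel of $p$. It kills the weights of the nonzero coordinates, and the differences $\chi_B-\chi_{B'}$ of the types that occur. By ($*$), some $\chi_B$ lies in the span of these characters. That span is a proper subspace. It is therefore spanned by fewer than $k$ elements of the list
\[
\rho_i,\qquad\vartheta,\qquad\tau_B-\tau_{B'}+(|B|-|B'|)\vartheta,\qquad\omega_1,\dots,\omega_k .
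\]
The list does not depend on $N$, and any such spanning set omits some $\omega_j$. For Zariski general $(\omega_j)$, no $\chi_B^0-\sum\omega_j$ lies in any of these finitely many subspaces. Each $\chi_B$ then lies in a given one of them for at most one $N$.
\end{proof}

\subsection{$\C^*$-action and fixed loci}
Take $N$ so large that also $\chi_{\{1,\dots,c\}}\in\mathcal C$, which is possible because $c\geq2$. Let $T=\C^*$ act with weight $1$ on $y$ and $u$, with weight $-1$ on $p''$, and trivially on $x$ and $p'$. Denote its equivariant parameter by $\lambda$. The ring $\C[AM]^{\widehat G}$ is a quotient of $\C[x,y,u]^G$, so the affine quotient embeds in a representation $\C^{n'}$ of $T$ with positive weights. Hence the fixed loci of $M$ and of its spaces of stable maps are proper. As usual, fixed loci are taken after a finite cover of $T$.

\begin{lemma}\label{lem:fixed}
The locus $\{y=u=p''=0\}$ in $M$ is $Y$. It is open and closed in $M^T$, with normal bundle
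\[
\cN=L_{-\vartheta}^{\oplus N}\oplus\bigoplus_jL_{-\omega_j}\oplus\bigoplus_bL_{\tau_b+\vartheta}^{\oplus N},
\]
where the three summands have weights $1,1,-1$. There is a character $\chi_0$ of $\widehat G$ such that $L_{\chi_0}$ has $T$-weight zero on $Y$ and nonzero $T$-weight on every other component of $M^T$.
\end{lemma}

\begin{proof}
On this locus $p'$ is invertible, and we use $GL_c$ to make it the identity. The equation becomes $s(x)+p''y=0$. By ($*$), semistability on the locus means $x\in AY^{ss}$. So the locus is $Y$, and it is cut out transversally by $(y,u,p'')$. This proves the first two statements.

At any fixed point, $T$ acts through a rational cocharacter of $\widehat G$. Suppose all characters vanish on it. Its $G$-component is then zero, so $y=u=0$. Its $GL_c$-component has trace zero, and has weight $0$ on the image of $p'$ and weight $-1$ on the image of $p''$. So $p''=0$, and the point is in $Y$. Thus a general $\chi_0$ has the required property.
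\end{proof}

\subsection{Polynomiality}
Degrees $d$ in $M$ are recorded by characters of $\widehat G$. They lie in a fixed lattice, and they are nonnegative on the open chamber containing $\kappa$. So $d(\kappa)>0$ for $d\neq0$, and only finitely many degrees have $d(\kappa)$ below a given bound. The grading of the theory is $\deg q^d=d(\kappa)$.

\begin{lemma}\label{lem:poly}
The series $\sigma_M=[zI^M-z]_+$ is independent of $z$ and polynomial in the $q^d$, and $I^M=S^{M*}_{\sigma_M}1$. Each equivariant class $\Omega^{M,\sigma_M}_{g,m}(a_1,\dots,a_m)$ is polynomial in the $q^d$.
\end{lemma}

\begin{proof}
The coefficient of $q^d$ in $[zI^M-z]_+$ is a nonlocalized class, polynomial in $z$, of degree $1-d(\kappa)<1$. So it does not involve $z$, and it vanishes for $d(\kappa)>1$. Now apply Theorem \ref{thm:zhou}.

We may take the $a_i$ homogeneous and nonlocalized. The spaces of stable maps are proper over $\Mb_{g,m}\times\C^{n'}$. Hence the coefficient of $q^d$ in the class, defined by localization, lies in $\lambda^{-n'}H^*(\Mb_{g,m})[\lambda]$. Its degree is $(g-1)\dim M+\sum\deg a_i-d(\kappa)$. It therefore vanishes when $d(\kappa)$ is large.
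\end{proof}

\section{Localization analysis}\label{sec:loc}

Let $\Bbbk=\C(\lambda^{1/\ell})$. Let $\Lambda_M$ be the domain of series $\sum c_dq^d$ over $\Bbbk$, with $d$ in the degree lattice, that have finitely many terms below any bound on $d(\kappa)$. Let $\fm_M$ consist of the series supported on $d(\kappa)>0$. Restriction identifies the localized state space $H_M$ of $M$ with that of $M^T$. The superscript $\tw$ denotes the theory of $M^T$ twisted by the inverse equivariant Euler class of its normal bundle. From now on, rational functions of $z$ are expanded at $z=0$.

\subsection{Localization in all genera}

\begin{proposition}\label{prop:loc}
There are $\sigma'\in H_M\otimes\fm_M$ and a unitary $R(z)\in\mathrm{End}(H_M)[[z]]\otimes\Lambda_M$, congruent to $1$ modulo $\fm_M$, such that
\[
S^{M*}_{\sigma_M}(z)=S^{\tw*}_{\sigma'}(z)R(z),\qquad
\Omega^{M,\sigma_M}=\Omega^{\tw,\sigma',v'}\cdot R,\qquad v'=R(z)1 .
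\]
\end{proposition}

\begin{proof}
A finite cover of $T$ acts on the domain of a fixed stable map. Call an irreducible component \emph{moving} if it is acted on nontrivially. Such a component is rational and has at most two special points, where $\bp$ has nonzero weight. Call a connected component of the union of the other components a \emph{piece}. Pieces map to $M^T$.

A node joining a piece to a moving component has nonzero smoothing weight, so it persists on its component of the fixed locus. The normalization sequence shows that localization contributions factor at such a node. The two sides are contracted with $\eta^{-1}$, and the smoothing contributes $(-\bp-\bp')^{-1}$. The order of the stabilizer of the node is absorbed in $\eta^{-1}$, as in the splitting axiom of \cite{AGV}. A piece contributes its twisted virtual class.

Let the superscript $\mv$ denote the sum over the fixed components on which the markings carrying $z$ or $z'$ lie on moving components. Define
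\begin{align*}
\epsilon(z)&=\sigma_M+\textstyle\sum_\alpha\cor{\tfrac{\phi_\alpha}{-z-\bp}}^{\mv}_{\sigma_M}\phi^\alpha,\\
L(z)a&=a+\textstyle\sum_\alpha\cor{a,\tfrac{\phi_\alpha}{-z-\bp}}^{\mv}_{\sigma_M}\phi^\alpha,\\
V(z,z')&=\textstyle\sum_{\alpha,\alpha'}\cor{\tfrac{\phi_\alpha}{-z-\bp},\tfrac{\phi_{\alpha'}}{-z'-\bp}}^{\mv}_{\sigma_M}\phi^\alpha\otimes\phi^{\alpha'}.
\end{align*}
These are power series in $z$ and $z'$.

\emph{Genus zero.} In the $J$-function of $M$, the distinguished marking lies on a moving component or on a piece. In the second case, everything attached to that piece sums to insertions of $\epsilon(\bp)$. So the $J$-function equals $J^{\tw}(\epsilon,z)$. Let $\sigma'$ and $v'$ be given by (A), and write $S=S^{\tw}_{\sigma'}$. The same division into cases, with \eqref{eq:tangent}, gives
\[
S^{M*}_{\sigma_M}(-z)=S^*(-z)R(-z),\qquad\text{where }R(-z):=[S(z)L(z)]_+ .
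\]
It follows that $R$ is unitary and $v'=R(z)1$.

Next localize the left side of \eqref{eq:two} for $M$, at $(-z,-z')$. The components with both markings on one piece give the twisted two-point function. By \eqref{eq:tangent} applied in each variable, the others give
\[
\big(S^*(-z)\otimes S^*(-z')\big)\big[(S(z)\otimes S(z'))V\big]_+ .
\]
Using \eqref{eq:two} for both theories, we obtain
\begin{equation}\label{eq:V}
\big[(S(z)\otimes S(z'))V\big]_+=\frac{\eta^{-1}-(R(-z)\otimes R(-z'))\eta^{-1}}{z+z'} .
\end{equation}

\emph{All genera.} Call a piece \emph{essential} if it is not contracted to a point by stabilization to $\Mb_{g,m}$. Moving components are always contracted. So each connected subcurve outside the essential pieces has genus zero and is of one of three kinds. It is attached at one node and carries none of the $m$ markings; or it is attached at one node and carries one of them; or it is attached at two nodes and carries none.

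The essential pieces are thus the vertices of a stable graph. Subcurves of the first kind, together with the $\sigma_M$-markings on a piece, sum to insertions of $\epsilon(\bp)$. Those of the second kind, together with the case of a marking on the piece itself, sum to $L(\bp)a_i$. Those of the third kind sum to $V(\bp,\bp')$ on the edges. Apply (B) at each vertex. The vertices become $\Omega^{\tw,\sigma',v'}$, the legs become $R(-\psi)a_i$, and the edges become \eqref{eq:V}.
\end{proof}

\subsection{Restriction of the $I$-functions to $Y$}
Let $\mathfrak U\subset[AM/\widehat G]$ be the open substack where $\det p'$ and the variables added in Proposition \ref{prop:good} are nonzero. Inside $\mathfrak U$, the equations $y=u=p''=0$ cut out $[AY'/G']$.

The stack $[Z_h/G']$ is projective over $[AY'/G']$. By equivariant compactification and resolution, there is a smooth $\widehat G$-variety $\widehat Z_h$, projective over $AM\cap\{y=u=p''=w_h=0\}$, whose quotient stack restricts to $[Z_h/G']$ over $\mathfrak U$. Let $T$ act trivially on it. By (P1) and (P2), $\gamma_a$ extends to a homogeneous class $\hat\gamma_a$ on $[\widehat Z_h/\widehat G]$. Put
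\[
I^M_a=t_h^{-1}I_{\widehat Z_h,\hat\gamma_a}.
\]
The vector $P$ of Lemma \ref{lem:cap} is homogeneous, and its coefficients have nonnegative degree. So it has finitely many terms. Hence
\begin{equation}\label{eq:Pa}
I^M_a=S^{M*}_{\sigma_M}P_a,\qquad P_a\text{ polynomial in }z\text{ and in the }q^{\pm d}.
\end{equation}

Write $q^d=q^\beta t^{\mathbf m}$, where $\beta$ is a degree for the original presentation. Here $t$ consists of the variables of both extensions and one more variable, whose exponent is the degree of the line bundle of which $\det p'$ is a section. Let $\nu$ run over the line bundles in $\cN$, and put
\[
\Delta_d(\nu)=\frac{\prod_{j\le0}(c_1^T(\nu)+jz)}{\prod_{j\le d}(c_1^T(\nu)+jz)}\qquad(j\in d+\Z).
\]

\begin{lemma}\label{lem:restrict}
The series $I^M|_Y$ and $I^M_a|_Y$ contain no negative power of any variable $t$. At $t=0$ they equal
\[
\sum_\beta q^\beta I_\beta\prod_\nu\Delta_{\beta(\nu)}(\nu)
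\qquad\text{and}\qquad
\sum_\beta q^\beta I_{a,\beta}\prod_\nu\Delta_{(\beta+d_h)(\nu)-1}(\nu).
\]
\end{lemma}

\begin{proof}
By $T$-localization, only $T$-fixed quasimaps whose value at $\infty$ is in $Y$ contribute to the restriction. Each exponent in $\mathbf m$ is the degree of a line bundle with a section that is nonzero on $Y$. So it is a nonnegative integer. If there is a lift to $\widehat Z_h$, the section for $t_h$ vanishes at $0$, so that exponent is at least $1$. This proves the first statement.

For the terms remaining at $t=0$, all the other sections vanish nowhere. The quasimap therefore lands in $\mathfrak U$. The torus $T$ acts on it by automorphisms of the principal bundle. These are trivial at $\infty$, hence everywhere, so $y=u=p''=0$. The fixed loci, with their obstruction theories, are thus the ones defining $I_\beta$ and $I_{a,\beta}$.

The additional moving part is $R\Gamma(f^*\cN)$ in the first case and $R\Gamma(f^*\cN(-0))$ in the second. Restriction to the inertia stack of $Y$ multiplies by the Euler class of the invariant part of $\cN$. Together these give the factors $\Delta$.
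\end{proof}

\section{Algebraicity from polynomiality}\label{sec:proof}

From here on $\sigma'$, $v'$ and $\Omega^{\tw}$ denote the components belonging to $Y$. Let $\pi_Y$ be the projection of $H_M$ to this summand, and put $e'_a=\pi_YRP_a$. By Lemma \ref{lem:poly}, Proposition \ref{prop:loc} and \eqref{eq:Pa},
\begin{equation}\label{eq:prime}
v'=S^{\tw}_{\sigma'}(-z)\,I^M|_Y,\qquad e'_a=S^{\tw}_{\sigma'}(-z)\,I_a^M|_Y,
\end{equation}
and these vectors have no negative powers of $z$.

\subsection{The limit}
We rescale by powers of $\lambda$ as follows.
\begin{itemize}
\item Put $Q^\beta=\lambda^{-\beta(\det\cN)}q^\beta$.
\item Identify $\phi\in H$ with $\lambda^{-\age(\cN)}\phi\in H_M$, where the age is taken on the sector of $\phi$.
\item In the theories of $M$ and $M^T$, multiply the pairing by $\lambda^{\rk\cN}$ and the genus $g$ classes by $\lambda^{(1-g)\rk\cN}$. This changes no $S$-operator and commutes with graph sums.
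\item Multiply $I_a^M$, $P_a$ and $e_a'$ by $\lambda^{d_h(\det\cN)-\rk\cN}$.
\end{itemize}
Let $\cO\subset\Lambda_M$ be the ring of series $\sum c_{\beta,\mathbf m}Q^\beta t^{\mathbf m}$ with $\mathbf m\ge0$, such that $c_{\beta,0}$ is regular at $\lambda=\infty$ and vanishes unless $q^\beta\in\Lambda$. Define the ring homomorphism
\[
\spc:\cO\to\Lambda,\qquad\sum c_{\beta,\mathbf m}Q^\beta t^{\mathbf m}\longmapsto\sum c_{\beta,0}(\infty)\,q^\beta .
\]
Let $\cO'$ be the localization of $\cO$ at the kernel. Then $\spc$ extends to a map $\cO'\to\Frac\Lambda$.

\begin{lemma}\label{lem:limit}
The coefficients of $\sigma'$, $v'$ and $e'_a$ lie in $\cO$. Their images $\sigma$, $v$, $e_a$ satisfy Theorem \ref{thm:main}(1). The $e'_a$ form a basis of $H\otimes\cO'[[z]]$, the classes $\Omega^{\tw,\sigma',v'}\cdot\hat e'$ have coefficients in $\cO'$, and
\[
\spc\big(\Omega^{\tw,\sigma',v'}\cdot\hat e'\big)=\Omega^{\sigma,v}\cdot\hat e .
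\]
\end{lemma}

\begin{proof}
The summands of $\cN$ of weight $-1$ occur with even multiplicity, so they produce no signs below. By Riemann--Roch, the twisting class is
\[
e_T(R\pi_*f^*\cN)^{-1}=\lambda^{(g-1)\rk\cN-\beta(\det\cN)+\sum_i\age_i(\cN)}\big(1+O(\lambda^{-1})\big).
\]
After rescaling, the twisted classes and pairing therefore have coefficients in $\cO$, and they specialize to those of $Y$.

Similarly $\prod_\nu\Delta_{d(\nu)}(\nu)=\lambda^{-\sum\lceil d(\nu)\rceil}(1+O(\lambda^{-1}))$. The number $\lceil d(\nu)\rceil-d(\nu)$ is the age of $\nu$ on the sector containing the term of degree $d$. By Lemma \ref{lem:restrict}, $I^M|_Y$ and $I_a^M|_Y$ have coefficients in $\cO$, and they specialize to $I$ and $I_a$.

The iteration \eqref{eq:iterate} for $\sigma'$ stays in $\cO$ and commutes with $\spc$. By \eqref{eq:prime}, $v'$ and $e_a'$ have coefficients in $\cO$ and specialize to $S_\sigma(-z)I$ and $S_\sigma(-z)I_a$. These two series thus have no negative powers of $z$. Their Novikov coefficients are Laurent polynomials in $z$, so (1) follows.

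Finally $\spc\det e'(0)=\det e(0)\equiv1$ modulo $\fm$, so $\det e'(0)$ is a unit in $\cO'$. The passage from $e'$ to $\hat e'$ and each graph sum use only ring operations and the inverses of $e'(0)$ and of the pairing. They therefore commute with $\spc$.
\end{proof}

Let $K_M=\Bbbk(q,t)\subset\Frac\Lambda_M$ be the field generated over $\Bbbk$ by the monomials $q^d$.

\begin{lemma}\label{lem:special}
If $K'\subset\Frac\Lambda_M$ is a finite extension of $K_M$, then $K=\spc(K'\cap\cO')$ is a finite extension of $\C(q)$.
\end{lemma}

\begin{proof}
The image is a subring of a field and contains $\C(q)$. So it suffices to bound its dimension over $\C(q)$. Take more than $[K':K_M]$ elements $f_i\in K'\cap\cO'$. They satisfy a nontrivial relation $\sum c_if_i=0$, where the $c_i$ are Laurent polynomials in $Q$, $t$ and $\lambda^{1/\ell}$. After multiplying by a common denominator outside the kernel of $\spc$, we may assume $f_i\in\cO$.

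Take the coefficient of the lexicographically smallest monomial $t^{\mathbf m}$ that occurs in the $c_i$. Since the $f_i$ have no negative powers of $t$, this gives a nontrivial relation among the $f_i|_{t=0}$. Divide it by the largest power of $\lambda$ in its coefficients and let $\lambda\to\infty$. The result is a nontrivial relation among the $\spc f_i$ over $\C(q)$.
\end{proof}

\subsection{The spectral projector}

\begin{lemma}\label{lem:proj}
There is a finite extension $K'\subset\Frac\Lambda_M$ of $K_M$ such that $\Pi(z)=R^{-1}\pi_YR$ has entries in $K'[[z]]$.
\end{lemma}

\begin{proof}
Write $\nabla^M_{\chi_0}=z\partial+C$, with $\chi_0$ as in Lemma \ref{lem:fixed}. By Lemma \ref{lem:poly}, $C$ has entries in $K_M$. By \eqref{eq:conn} and Proposition \ref{prop:loc}, $R$ intertwines the connections of $M$ and of the twisted theory. The latter commutes with $\pi_Y$. Hence
\begin{equation}\label{eq:Pi}
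z\partial\Pi+[C,\Pi]=0,\qquad\Pi^2=\Pi .
\end{equation}

Write $\Pi=\sum\Pi_jz^j$. Let $F_1$ and $F_2$ be the characteristic polynomials of $C$ on the image and the kernel of $\Pi_0$. Modulo $\fm_M$, the operator $C$ is the cup product with $c_1^T(L_{\chi_0})$. This is nilpotent on the summand of $Y$ and invertible on the other summands. So the resultant of $F_1$ and $F_2$ is nonzero. Since $F_1F_2$ has coefficients in $K_M$, the coefficients of the two monic factors generate a finite extension $K'$. By B\'ezout's identity, $\Pi_0$ is a polynomial in $C$ over $K'$. The field $K'$ is stable under all $\partial_\chi$, being algebraic over $K_M$.

Decompose matrices into blocks with respect to $\Pi_0$. For $j\ge1$, \eqref{eq:Pi} gives
\[
[C,\Pi_j]=-\partial\Pi_{j-1},\qquad
\Pi_0\Pi_j+\Pi_j\Pi_0-\Pi_j=-\sum_{0<i<j}\Pi_i\Pi_{j-i}.
\]
The first equation determines the off-diagonal blocks of $\Pi_j$, because $F_1$ and $F_2$ are coprime. The second determines the diagonal blocks. By induction, all $\Pi_j$ have entries in $K'$.
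\end{proof}

\subsection{Proof of Main Theorem}
Part (1) was proved in Lemma \ref{lem:limit}. Take $K'$ from Lemma \ref{lem:proj} and $K$ from Lemma \ref{lem:special}.

The vectors $\Pi P_a$ have entries in $K'[[z]]$, and $R\Pi P_a=e'_a$. By Lemma \ref{lem:limit} they form a basis of the image of $\Pi$. The pairing and the connection of $M$ are defined over $K_M$, and the connection commutes with $\Pi$. So the Gram matrix of this basis lies over $K'[[z]]$, and so do the coordinates of $\Pi1$ and of $\nabla^M_\chi\Pi P_a$. Applying $R$ identifies these with the Gram matrix of $e'$ and the coordinates of $v'$ and $\nabla^{\tw}_\chi e_a'$. The latter also lie over $\cO'[[z]]$. Applying $\spc$ proves (2).

The image and the kernel of $\Pi$ are orthogonal for the form $(a(-z),b(z))$, since $R$ is unitary. Make the basis $(\Pi P_a)$ unitary as in \S\ref{subsec:gw}, and do the same with any $K'[[z]]$-basis of the kernel. Together they form a unitary matrix $B(z)$ over $K'[[z]]$. By Lemma \ref{lem:poly}, the classes $\Omega^{M,\sigma_M}\cdot B$ have coefficients in $K'$, as each is a finite sum.

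By Proposition \ref{prop:loc} and \eqref{eq:compose}, these classes are also the graph sum of the translated twisted theory of $M^T$ for the matrix $RB$. This matrix is block diagonal, and its block on $Y$ is $\hat e'$. So no edge joins a vertex on $Y$ to a vertex on another fixed component. Put all $m\ge1$ insertions in the block of $Y$. Since stable graphs are connected, all vertices then lie on $Y$, and the sum is
\[
\Omega^{\tw,\sigma',v'}\cdot\hat e' .
\]
Its coefficients thus lie in $K'$, and by Lemma \ref{lem:limit} they lie in $\cO'$. Applying $\spc$ gives $\Omega^B$, which proves (3).\qed

\begin{proof}[Proof of Corollary \ref{cor:fg}]
Set $\deg q^\beta=\beta(\kappa_Y)\geq0$ and $\deg z=1$. Then $e_a$ is homogeneous of degree $\deg\phi_a$, so it is polynomial in $z$. The vector $v$ has degree $0$, so $v=I_0\cdot1$.

Let $\mathcal R$ be the algebra in the statement. By (2), $v$ is a $K$-linear combination of the $e_a(0)$, so $I_0\in\mathcal R$. Also $\nabla_\chi e=eA_\chi$ for a matrix $A_\chi$ over $K[[z]]$. Hence
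\[
z\partial_\chi e=eA_\chi-e(0)A_\chi(0)e(0)^{-1}e ,
\]
so $\mathcal R$ is closed under $\partial_\chi$. Finally, \eqref{eq:compose} gives $\Omega^\sigma_{g,m}=I_0^{2g-2+m}(\Omega^B\cdot\hat e^{-1})_{g,m}$ for $m\ge1$, and $\hat e^{-1}$ has coefficients in $\mathcal R$. The case $m=0$ follows, since $\Omega^\sigma_{g,1}(1)$ is the pull-back of $\Omega^\sigma_{g,0}$.
\end{proof}

\section{Two examples}\label{sec:example}

\subsection{The plane cubic}
This example illustrates the conventions. There are no twisted sectors, so we can apply \eqref{eq:explicit} directly to the blow-up $Z$ of the cone $AY$ at its vertex. For $\beta=d>0$, the locus $Z^\beta$ is the exceptional curve. Let $D$ be the hyperplane class and $\partial=q\,d/dq$. Then \eqref{eq:explicit} gives
\[
I_{Z,1}=I,\qquad I_{Z,D}=(D+z\partial)I,\qquad I_{Z,\gamma}=\gamma\quad\text{for }\gamma\in H^1(Y).
\]
Write $I=I_0(1+\sigma_1D/z)$ and $\alpha=1+\partial\sigma_1$. It is classical that $I_0^2\alpha=(1-27q)^{-1}$. The even part of the frame is
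\[
e_1=v=I_0\cdot1,\qquad e_2=I_0\alpha D+z\,\partial I_0\cdot1 .
\]
Its Gram matrix is independent of $z$, with $\Phi_{12}=3/(1-27q)$. The edge term is $\frac{\partial I_0}{3I_0\alpha}\,1\otimes1$.

We have $\int\Omega^\sigma_{1,1}(D)=-\frac18E_2(q^3e^{3\sigma_1})$, where $E_2$ is the Eisenstein series. The two stable graphs of type $(1,1)$ give
\[
\int_{\Mb_{1,1}}\Omega^B_{1,1}(e_2)=-\frac\alpha8E_2(q^3e^{3\sigma_1})+\frac{\partial I_0}{2I_0}
=\frac{-1+9q+243q^2+6561q^3+\cdots}{8}.
\]
These are the first terms of $-(1-36q)/(8(1-27q))$.

\subsection{The field extension is necessary}
Present $Y=X=\PP^1$ by the weights $(1,0),(1,-2),(0,1)$ of $(\C^*)^2$. This is the extension with $v_1=(0,2)$, and
\[
I=\sum_{d,k\ge0}\frac{q^dt^k}{k!\,z^k}\cdot
\frac{\prod_{j\le0}(D+jz)^2}{\prod_{j\le d}(D+jz)\prod_{j\le d-2k}(D+jz)} .
\]
Put $\Theta_1=D+zq\partial_q-2zt\partial_t$ and $\Theta_2=zt\partial_t$. Comparing coefficients gives
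\[
(\Theta_1+2\Theta_2)\Theta_1I=qI,\qquad\Theta_2I=t\,\Theta_1(\Theta_1-z)I .
\]
Apply \eqref{eq:conn} and set $z=0$. Since $v(0)$ is invertible in the quantum ring, the $2\times2$ connection matrix $A$ of $\Theta_1$ at $z=0$ satisfies
\[
2tA^3+A^2-q=0
\]
in any frame. This cubic is irreducible over $\C(q,t)$, and its discriminant $4q(1-27qt^2)$ is not a square. Its Galois group is $S_3$, so it stays irreducible after adjoining roots of $q$ and $t$. Hence $A$ cannot have rational entries, and Theorem \ref{thm:main} would be false with $K$ replaced by the field of rational functions.

\begin{thebibliography}{99}

\bibitem{AGV} D.~Abramovich, T.~Graber and A.~Vistoli, \emph{Gromov--Witten theory of Deligne--Mumford stacks}, Amer. J. Math. \textbf{130} (2008).

\bibitem{BCOV} M.~Bershadsky, S.~Cecotti, H.~Ooguri and C.~Vafa, \emph{Kodaira--Spencer theory of gravity and exact results for quantum string amplitudes}, Comm. Math. Phys. \textbf{165} (1994).

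\bibitem{CGL} H.-L.~Chang, S.~Guo and J.~Li, \emph{BCOV's Feynman rule of quintic $3$-folds}, arXiv:1810.00394.

\bibitem{CCK} D.~Cheong, I.~Ciocan-Fontanine and B.~Kim, \emph{Orbifold quasimap theory}, Math. Ann. \textbf{363} (2015).

\bibitem{CK} I.~Ciocan-Fontanine and B.~Kim, \emph{Big $I$-functions}, arXiv:1401.7417.

\bibitem{CKM} I.~Ciocan-Fontanine, B.~Kim and D.~Maulik, \emph{Stable quasimaps to GIT quotients}, J. Geom. Phys. \textbf{75} (2014).

\bibitem{CG} T.~Coates and A.~Givental, \emph{Quantum Riemann--Roch, Lefschetz and Serre}, Ann. of Math. \textbf{165} (2007).

\bibitem{CGT} T.~Coates, A.~Givental and H.-H.~Tseng, \emph{Virasoro constraints for toric bundles}, arXiv:1508.06282.

\bibitem{Del} P.~Deligne, \emph{Th\'eorie de Hodge II, III}, Publ. Math. IH\'ES \textbf{40} (1971) and \textbf{44} (1974).

\bibitem{FL} H.~Fan and Y.-P.~Lee, \emph{Towards a quantum Lefschetz hyperplane theorem in all genera}, Geom. Topol. \textbf{23} (2019).

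\bibitem{Giv1} A.~Givental, \emph{Semisimple Frobenius structures at higher genus}, Int. Math. Res. Not. (2001).

\bibitem{Giv2} A.~Givental, \emph{Symplectic geometry of Frobenius structures}, in: Frobenius manifolds, Aspects Math. E36, Vieweg, 2004.

\bibitem{GP} T.~Graber and R.~Pandharipande, \emph{Localization of virtual classes}, Invent. Math. \textbf{135} (1999).

\bibitem{GJR} S.~Guo, F.~Janda and Y.~Ruan, \emph{Structure of higher genus Gromov--Witten invariants of quintic $3$-folds}, arXiv:1812.11908.

\bibitem{JSZ} F.~Janda, N.~Sultani and Y.~Zhou, \emph{Gromov--Witten invariants of non-convex complete intersections in weighted projective stacks}, arXiv:2409.06193.

\bibitem{KKLL} Y.-H.~Kiem, I.-K.~Kim, H.~Lee and K.-S.~Lee, \emph{All complete intersection varieties are Fano visitors}, Adv. Math. \textbf{311} (2017).

\bibitem{Lei} P.~Lei, \emph{Higher-genus Gromov--Witten theory of one-parameter Calabi--Yau threefolds I, II}, preprints, 2024.

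\bibitem{Ok} A.~Okounkov, \emph{Lectures on K-theoretic computations in enumerative geometry}, arXiv:1512.07363.

\bibitem{PPZ} R.~Pandharipande, A.~Pixton and D.~Zvonkine, \emph{Relations on $\Mb_{g,n}$ via $3$-spin structures}, J. Amer. Math. Soc. \textbf{28} (2015).

\bibitem{Tseng} H.-H.~Tseng, \emph{Orbifold quantum Riemann--Roch, Lefschetz and Serre}, Geom. Topol. \textbf{14} (2010).

\bibitem{Wang} J.~Wang, \emph{A mirror theorem for Gromov--Witten theory without convexity}, arXiv:1910.14440.

\bibitem{Webb} R.~Webb, \emph{Abelianization and quantum Lefschetz for orbifold quasimap $I$-functions}, arXiv:2109.12223.

\bibitem{Zhou} Y.~Zhou, \emph{Quasimap wall-crossing for GIT quotients}, Invent. Math. \textbf{227} (2022); arXiv:1911.02745.

\bibitem{Zong} Z.~Zong, \emph{Equivariant Gromov--Witten theory of GKM orbifolds}, arXiv:1604.07270.

\end{thebibliography}
\end{document}
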